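\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Teo}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\fA}{\mathfrak A}
\newcommand{\e}{\varepsilon}
\newcommand{\dt}{\delta}
\newcommand{\p}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The Taylor series of Mather's $\beta$-function]{The Taylor series of Mather's $\beta$-function converges only for elliptic billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
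We study the Taylor coefficients at zero of Mather's $\beta$-function of a smooth strictly convex billiard. We estimate them uniformly in the order and show that their growth determines the Gevrey class of the boundary. We then prove that convergence of the series forces integrability near the boundary. By the recent solution of the near-boundary Birkhoff conjecture, the series therefore converges exactly for ellipses. Thus every ellipse is determined by these coefficients, although finitely many of them suffice only for a disc. We also remove the non-coincidence condition of Marvizi and Melrose. It follows that every ellipse is determined by its length spectrum, and by its Laplace spectrum, among smooth strictly convex domains.
\end{abstract}

\maketitle

\section{Introduction}

This note concerns the Taylor series at zero of \emph{Mather's $\beta$-function} of a Birkhoff billiard. Sorrentino \cite{S} expressed its coefficients up to order nine through the curvature of the boundary, and deduced that two of them single out the disc. Our aim is to control the coefficients of all orders, and to find out what their growth says about the table.

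Throughout, a \emph{strictly convex domain} is a bounded domain $\Omega\subset\R^2$ whose boundary is a $C^\infty$ closed curve of positive curvature $k$. We write $s$ for arc-length and $\ell_0$ for the perimeter. The billiard map acts on the cylinder $\R/\ell_0\Z\times(0,\pi)$ of pairs $(s,\vartheta)$, where $\vartheta$ is the angle of reflection. See \cite{Siburg} for background.

\medskip
\noindent{\bf 1.1 - Mather's $\beta$-function and its Taylor coefficients.}

The value $-\beta(\omega)$ is the largest average chord length of a sequence of boundary points with rotation number $\omega$. In particular, $-q\beta(p/q)$ is the maximal length of a periodic orbit with $q$ reflections and winding number $p$. As $\omega\to0^+$ there is an asymptotic expansion
\begin{equation}\label{series}
\beta(\omega)\sim\sum_{n\ge1}\beta_n\frac{\omega^n}{n!},\qquad \beta_{2n}=0,
\end{equation}
whose coefficients are equivalent to the invariants of Marvizi and Melrose \cite{MM}. The main theorem of \cite{S} computes $\beta_1,\dots,\beta_9$. Vig \cite{Vig} showed that the highest derivative of $k$ enters each $\beta_n$ quadratically, with an explicit constant, and deduced that the domains with given coefficients form a compact set. His result does not bound the remaining terms uniformly in $n$.

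In general the $\beta_n$ do not determine the domain \cite{BK}. On the other hand, two \emph{ellipses} with the same $\beta_1$ and $\beta_3$ are isometric \cite[Proposition 1]{S}; see \cite{Bialy,Fierobe} for related results within the family of ellipses. Sorrentino asked for a characterization of ellipses analogous to that of the disc.

\medskip
\noindent{\bf Question I.} \emph{Do the coefficients $\beta_n$ determine an ellipse among all strictly convex domains?}

\medskip
\noindent{\bf 1.2 - Integrability near the boundary.}

After the local results \cite{KS,Koval}, the Birkhoff conjecture was recently settled in two preprints \cite{O1,O2}. We use the following form \cite[Theorem 1.1]{O1}.

\medskip
\noindent{\bf Theorem (OpenAI).} \emph{Let $\Omega$ be strictly convex. Suppose that an invariant open annulus contains $\{0<\vartheta<\eta\}$ for some $\eta>0$, and is the image of $\mathbb S^1\times(0,1)$ under a homeomorphism whose leaves are essential invariant curves. Then $\Omega$ is an ellipse.}

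\medskip
Together with Mather's differentiability criterion \cite{Mather}, this identifies an ellipse from the values of $\beta$ on an interval $(0,\e)$. The series \eqref{series} carries less information. Non-integrability appears in the corners of $\beta$ at the rationals, and these are smaller than any power of $\omega$. In the parallel setting of Birkhoff normal forms, Krikorian \cite{Kri} points out the difficulty of passing from convergence of a Taylor series to analyticity of the function.

\medskip
\noindent{\bf Question II.} \emph{For which tables does \eqref{series} converge?}

\medskip
\noindent{\bf 1.3 - Length spectrum and Laplace spectrum.}

The \emph{length spectrum} is the set of lengths of all periodic orbits, with no marking. Marvizi and Melrose \cite{MM} proved that the Laplace spectrum determines the $\beta_n$ under a \emph{non-coincidence condition}: $\ell_0$ must not be a limit from below of lengths of orbits winding more than once. Hezari and Zelditch \cite{HZ} proved that ellipses of small eccentricity are determined by their Laplace spectrum among all smooth domains. Koval \cite{Koval} proved that almost every ellipse is so determined among nearby domains.

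\medskip
\noindent{\bf 1.4 - Main results.}

We say that $\p\Omega$ is of \emph{Gevrey class} $\nu\ge1$ if $|d^jk/ds^j|\le C^{j+1}j!^\nu$ for some $C$ and all $j$. Class $1$ means real analytic. Discs count as ellipses.

\begin{Teo}\label{main}
Let $\Omega$ be a strictly convex domain.
\begin{itemize}
\item[(i)] For each $\nu\ge1$, the boundary is of Gevrey class $\nu$ if and only if, for some $C$,
\[
|\beta_n|/n!\le C^{n+1}\,n!^{\nu}\qquad\text{for all }n.
\]
\item[(ii)] If \eqref{series} has positive radius of convergence, then $\p\Omega$ is analytic and a neighbourhood of $\{\vartheta=0\}$ is continuously foliated by invariant graphs.
\item[(iii)] The series \eqref{series} has positive radius of convergence if and only if $\Omega$ is an ellipse.
\end{itemize}
\end{Teo}

\begin{Cor}\label{cor1}
A strictly convex domain with the same coefficients $\beta_n$ as an ellipse is isometric to that ellipse.
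\end{Cor}

For a disc, $\beta_1$ and $\beta_3$ suffice \cite[Corollary 1]{S}. For any other ellipse, infinitely many coefficients are needed.

\begin{Prop}\label{finite}
Let $\mathcal E$ be an ellipse which is not a disc, and let $n\ge1$. There are analytic strictly convex domains, arbitrarily $C^\infty$-close to $\mathcal E$, which are not ellipses and have the same $\beta_1,\dots,\beta_{2n+1}$ as $\mathcal E$.
\end{Prop}

Next we remove the non-coincidence condition.

\begin{Teo}\label{spec}
If two strictly convex domains have the same length spectrum, the same Dirichlet spectrum, or the same Neumann spectrum, then they have the same coefficients $\beta_n$.
\end{Teo}

\begin{Cor}\label{cor2}
Among strictly convex domains, every ellipse is determined up to isometry by each of these three spectra.
\end{Cor}

\begin{Rem}
(1) The theorem of \cite{O1,O2} is used once, to deduce (iii) from (ii). Both corollaries depend on it. Parts (i) and (ii), Proposition \ref{finite} and Theorem \ref{spec} do not.

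(2) In Corollary \ref{cor2} the competing domain is assumed strictly convex. We do not prove that an ellipse of large eccentricity is spectrally determined among \emph{all} smooth domains.

(3) We use the Lagrangian approach to invariant curves of Levi and Moser \cite{LM}. Complex rotation numbers were applied to $\beta$ in \cite{CMSS,FKT}. The link between resonances and poles of a normal form is central to \cite{Kri}. The implication from analyticity to the bound in (i) is close to the exponential estimates of \cite{MRT}; the converse is the main point. Analyticity of the boundary, and a Newton scheme that controls a double division at resonances, also occur in \cite{O1,O2}, where a foliation is assumed from the start.
\end{Rem}

Section \ref{proof} contains the proofs of the two theorems and of the corollaries. In Section \ref{examples} we check the first coefficients, treat elliptic billiards, and prove Proposition \ref{finite}.

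\section{Proof of Theorem \ref{main}}\label{proof}

The steps are as follows:
\begin{itemize}
\item[\S\ref{s1} -] obtain a recursion for all the coefficients;
\item[\S\ref{s2} -] isolate their leading term, with a remainder uniform in the order;
\item[\S\ref{s3} -] deduce part (i);
\item[\S\ref{s4} -] identify the sum of a convergent series with the action of invariant curves of complex rotation number;
\item[\S\ref{s5} -] use this identity to remove the resonances;
\item[\S\ref{s6} -] construct the foliation and conclude.
\end{itemize}
Theorem \ref{spec} and the corollaries are proved in \S\ref{s7}. For a function $X$ on $\T=\R/2\pi\Z$ we write $X_n$ for its Fourier coefficients, $X'=\p X$ for its derivative, and $\av X=\cP X$ for its mean.

\subsection{A recursion for the coefficients}\label{s1}

Let $x\in\T$ be Lazutkin's parameter \cite{Laz}, given by $dx=\lambda^{-1}k^{2/3}ds$ with $2\pi\lambda=\int k^{2/3}ds$. Let $\varphi(x)$ be the tangent angle, and put
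\[
\mu=\varphi'=\lambda k^{1/3},\qquad b=\mu'/\mu .
\]
The velocity of the boundary is then $\lambda^3\mu^{-2}e^{i\varphi}$. We use the generating function
\[
L(x_-,x_+)=3\lambda^{-3}(\text{arc}-\text{chord}),
\]
whose minimal average action is $3\lambda^{-3}(\beta(\omega)+\ell_0\omega)$.

For $x_\pm=x\pm h$ and $|t|\le1$, set $B_t=\int_0^{th}b(x+r)\,dr$ and $I_t=\int_0^te^{B_r}dr$. Writing $\text{arc}^2-\text{chord}^2$ as a double integral gives
\begin{equation}\label{F}
L=h^3\mathcal F,\qquad \mathcal F=\frac{6Q}{P+\sqrt{P^2-h^2\mu^2Q}},\qquad P=\frac12\int_{-1}^1e^{-2B_t}dt,
\end{equation}
\[
Q=\frac14\iint_{[-1,1]^2}e^{-2B_t-2B_r}\,\frac{1-\cos\big(h\mu(I_t-I_r)\big)}{h^2\mu^2}\,dt\,dr .
\]
Near the origin, $\mathcal F$ is a convergent power series in $B\in C([-1,1])$ and $h^2\mu^2$. It is invariant under $B_t\mapsto B_{-t}$. To first order in $B$, at $h\mu=0$,
\[
P=1-\int B_t\,dt,\quad Q=\frac13+\int\Big(\frac16-\frac32t^2\Big)B_t\,dt,\quad \mathcal F=1+\frac32\int(1-3t^2)B_t\,dt .
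\]
As a Taylor series in $h$,
\begin{equation}\label{B}
B_t=thb+h^2\chi_t(h\p)b',\qquad \chi_t(\zeta)=(e^{t\zeta}-1-t\zeta)/\zeta^2 .
\end{equation}
Hence $\mathcal F=1+h^2G$, where $G\sim\sum G_jh^j$ is even in $h$ and each $G_j$ is a universal polynomial in $\mu,b,b',\dots$. We have $G_0=\Lambda(0)b'+g$, where
\[
g=-\frac25b^2-\frac1{20}\mu^2,\qquad \Lambda(\zeta)=\frac32\int_{-1}^1(1-3t^2)\chi_t(\zeta)\,dt .
\]
The values of the two constants in $g$ play no role in the proofs. The function $\Lambda$ is entire and even, and
\begin{equation}\label{Lam}
\Lambda(i\pi)=-18/\pi^4\ne0 .
\end{equation}

Put $\dt=\pi\omega$ and $X^\pm(\theta)=X(\theta\pm\dt)$. For $U(\theta)=\theta+u(\theta)$, with $u$ periodic of zero mean, define the action and its gradient
\[
\cA(U,\dt)=\av{L(U^-,U^+)},\qquad E(U,\dt)=[L_1(U^-,U^+)]^++[L_2(U^-,U^+)]^- .
\]
Here $L_1,L_2$ are the partial derivatives of $L$. Translation invariance of $\cA$ gives
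\begin{equation}\label{mean}
\av{U'E(U,\dt)}=0 .
\end{equation}

\begin{Lem}\label{real}
If $0<\dt<\pi/2$ and $U$ is real and smooth with $U'>0$, then
\[
|3\lambda^{-3}(\beta(\omega)+\ell_0\omega)-\cA(U,\dt)|\le2\pi\sup|U'E(U,\dt)| .
\]
\end{Lem}

\begin{proof}
The configurations $U(\theta+2j\dt)$, averaged over $\theta$, show that the minimal average action is at most $\cA$. For the other bound put $\tilde L(\theta,\theta_1)=L(U(\theta),U(\theta_1))$ and $S(\theta)=\int_0^\theta\tilde L_2(r-2\dt,r)\,dr$. Since $\tilde L_{12}<0$ for $0<\theta_1-\theta<2\pi$,
\[
\tilde L(\theta,\theta_1)\ge S(\theta_1)-S(\theta)+\big[\tilde L(\theta,\theta+2\dt)-S(\theta+2\dt)+S(\theta)\big].
\]
The bracket is periodic, with derivative $U'E$ and mean $\cA-2\dt\av{S'}$. Sum this inequality along a minimal orbit.
\end{proof}

Let $\cD=\sinh(\dt\p)/\dt$ and $\cC=\cosh(\dt\p)$. Set $p=\cD u$ and $y=\cC u$. The points $U^\pm$ have midpoint $\theta+y$ and half-distance $\dt(1+p)$. Thus, as formal series in $\dt$,
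\begin{equation}\label{act}
\cA=\dt^3\cP\big[(1+p)^3+\dt^2H\big],\qquad H(y,p)=\sum_{j,l\ge0}(\p^lG_j)\frac{y^l}{l!}\dt^j(1+p)^{j+5},
\end{equation}
and $E=\dt^3\big(-\cD[3(1+p)^2+\dt^2H_p]+\dt^2\cC H_y\big)$.

Extend $\cD^{-1}$ by zero on $\ker\p$. The chain rule gives $\p H=H_y(1+y')+H_pp'$. So the equation $(1-\cP)E=0$ reads $p=\Psi(p)$, where $y=\cC\cD^{-1}p$ and
\begin{equation}\label{Psi}
\Psi(p)=-\frac16(1-\cP)(3p^2+\dt^2H_p)+\frac{\dt^2}6\cD^{-1}\cC\big(\p H-H_yy'-H_pp'\big).
\end{equation}
On series without constant term, $\Psi$ raises the order in $\dt$ of differences. It therefore has a unique fixed point, obtained by iteration. The corresponding $u=\sum_{j\ge2}u_j\dt^j$ is real and even in $\dt$. It satisfies $E=0$, by \eqref{mean}. Write its action as $\dt^3A(\dt)$, with $A=\sum A_j\dt^j$. Lemma \ref{real}, applied to the truncations of $u$, gives
\begin{equation}\label{betaA}
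\beta(\omega)\sim-\ell_0\omega+\tfrac13\lambda^3\dt^3A(\dt),\qquad\dt=\pi\omega .
\end{equation}

\subsection{The leading term of the coefficients}\label{s2}

Call a positive, rapidly decreasing sequence $(\Phi_n)_{n\ge0}$ a \emph{majorant} if, for some $C_0$ and all $n\ge0$,
\[
\sum_{m=0}^n\Phi_m\Phi_{n-m}\le C_0\Phi_n,\qquad |X_{\pm n}|\le C_0\Phi_n\quad\text{for }X=b,\ b',\ \mu,\ g .
\]

\begin{Prop}\label{lead}
Let $\Phi$ be a majorant and $f=b'+g/\Lambda(i\pi)$. There are $C,\tau_0>0$ such that, for all $N\ge2$ and $0<\tau\le\tau_0$,
\begin{multline}\label{key}
\Big|\pi^{2N+2}A_{2N+6}+\frac{216}{\pi^8}(N+2)\sum_{M\ge1}M^{2N+2}|f_M|^2\Big|\\
\le C(\tau N+\log N)\sum_{M\ge1}M^{2N+2}\Phi_M^2+(CN/\tau)^{2N+6}.
\end{multline}
If moreover $\Phi_n=O(e^{-2\sigma_0n})$ with $\sigma_0>0$, then, for some $C$ and all $j$,
\begin{equation}\label{gev}
\sum_n|n|\,|(u_j)_n|\,e^{\sigma_0|n|}\le C^{j+1}j! .
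\end{equation}
\end{Prop}

\begin{proof}
Constants may depend on $\Phi$ and $C_0$, but not on $M$, $N$ or $\tau$.

\emph{Step 1: separating positive and negative frequencies.} Let $\mathfrak S$ be the algebra of power series $\sum X_{mn}z^mw^n$ with rapidly decreasing coefficients. Put $\p(z^mw^n)=i(m-n)z^mw^n$, and let $\cP$ keep the terms with $m=n$. The substitution $z=e^{i\theta}$, $w=e^{-i\theta}$ is a homomorphism onto $C^\infty(\T)$ which commutes with $\p$ and $\cP$.

We lift each of $X=b,\mu,g,G_0$ to $X_0+\sum_{n\ge1}(X_nz^n+X_{-n}w^n)$. For $j\ge1$ we lift $G_j$ by inserting the lifts of $b$ and $\mu$ in its polynomial expression. The recursion \eqref{Psi} makes sense over $\mathfrak S$ and over the quotients $\fA_M=\mathfrak S/(z^{M+1},w^{M+1})$, and it commutes with all these homomorphisms. Hence
\[
A_j=\sum_{M\ge0}A_{j,M},
\]
where $A_{j,M}$ is the coefficient of $\dt^jz^Mw^M$ in the lifted series $A$. It can be computed in any $\fA_{M'}$ with $M'\ge M$.

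On $\fA_M$ use the norm $\|X\|=C_0^2\max|X_{mn}|/(\Phi_m\Phi_n)$. It is submultiplicative, and $1,b,b',\mu,g$ are bounded independently of $M$. A function of $\p$ has norm at most the maximum of its symbol over $|n|\le M$. In particular $\|\p\|\le M$.

\emph{Step 2: the generating function.} Let $M$ be large and $|h|\le4/M$. In \eqref{B} we have $\chi_t(h\p)b'=O(1)$, so $B=O(|h|)$ and \eqref{F} converges in $\fA_M$. Expand it up to $O(|h|^4)$. The terms $h^3b^3$ and $h^3\mu^2b$ vanish by the symmetry $t\mapsto-t$. The only other term of order three is bilinear in $thb$ and $h^2\chi_t(h\p)b'$. Since $\chi_{-t}(\zeta)=\chi_t(-\zeta)$, it equals $h^3b\,(h\p)\Lambda_1(h\p)b'$ for an entire function $\Lambda_1$. Therefore
\[
G(h)=\Lambda(h\p)b'+g+h^2b\,\p\Lambda_1(h\p)b'+O(M^{-2}).
\]
The third term is $O(M^{-1})$. Its projection is $-h^2\cP[b'\Lambda_1(h\p)b']=O(M^{-2})$. So
\begin{equation}\label{G}
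G(h)=\Lambda(h\p)b'+g+O(M^{-1}),\qquad\cP G(h)=\cP g+O(M^{-2}).
\end{equation}
By Cauchy's estimate, $\|G_j\|\le C(M/4)^j$. Thus $\|H(y,p)\|\le Ce^{M\|y\|}$ for $|\dt|\le\pi/M$ and $\|p\|\le1/5$. For $\|y\|\le C/M$ and $\|p\|\le1/10$, each derivative of $H$ in $y$ therefore costs a factor $CM$, and each derivative in $p$ a factor $C$.

\emph{Step 3: the solution.} Let $M\ge N/\tau$ and $|\dt|\le r=(\pi/M)\sqrt{1-1/N}$. Put
\[
\zeta=M\dt/\pi,\qquad\kappa=\max_{0\le t\le1}|1-t\zeta^2|^{-1},\qquad\text{so that}\quad1\le\kappa\le N\le\tau M .
\]
We have $|n\dt/\sin n\dt|\le C$ for $|n|\le M/2$, and $|n\dt/\sin n\dt|\le C\kappa$ for $|n|\le M$. Hence
\[
\|\cC\|+\|\cD^{-1}\|\le C,\qquad\|\p\cD^{-1}\|\le C\kappa,\qquad\|\p\cD^{-2}\|\le C(1+\tau\kappa).
\]
If $\|p\|\le1/M$, then $\|y\|\le C/M$, $\|y'\|\le C\kappa/M$ and $\|p'\|\le1$. Estimating each term of \eqref{Psi} gives
\[
\|\Psi(p)\|\le C\kappa M^{-2}\le C\tau/M .
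\]
By Cauchy's estimate, $\Psi$ has Lipschitz constant $O(\tau)$ on $\|p\|\le1/(2M)$. For small $\tau_0$ it has a fixed point $p$ there. This fixed point is holomorphic in $\dt$ and vanishes at $\dt=0$, so its Taylor series is the formal solution.

Put $\mathcal T=\cD^{-1}\cC\p$, whose symbol is $n\dt\cot n\dt$ for $n\neq0$, and
\[
p_0=\Psi(0)=\frac{\dt^2}6\big(\mathcal TG(\dt)-(1-\cP)H_p(0,0)\big).
\]
Then
\[
\|p\|\le C\kappa M^{-2},\qquad\|p-p_0\|\le C\tau\kappa M^{-2},\qquad\|u\|\le C(1+\tau\kappa)M^{-2}.
\]
The last bound follows from $u=\cD^{-1}p_0+\cD^{-1}(p-p_0)$.

Now expand $H$ in \eqref{act} to first order in $(y,p)$. For the pairing $\cP[XY]$, the operator $\cC$ is symmetric and $\cD^{-1}$ is antisymmetric. So the linear terms contribute $-6\cP[p_0p]$, and
\[
A=1+\dt^2\cP G(\dt)-3\cP[p_0^2]+3\cP[(p-p_0)^2]+\cP[p^3]+O\big(M^{-2}(M\|u\|+\|p\|)^2\big).
\]
With \eqref{G} and $1/M\le\tau$, this gives
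\begin{equation}\label{Aexp}
A=1+\dt^2\cP g-\frac{\dt^4}{12}\cP\Big[\big(\mathcal T(\Lambda(\dt\p)b'+g)\big)^2\Big]+O\big(M^{-4}(\kappa+\tau\kappa^2)\big).
\end{equation}

\emph{Step 4: the coefficient.} The lifts of $b'$ and $g$ contain no mixed monomials. Moreover $M\dt\cot M\dt=-2/(1-\zeta^2)+O(1)$ and $\Lambda(iM\dt)=\Lambda(i\pi)+O(|1-\zeta^2|)$. So the coefficient of $z^Mw^M$ in \eqref{Aexp} is
\[
-\frac23\Lambda(i\pi)^2|f_M|^2\frac{\dt^4}{(1-\zeta^2)^2}+O\big(\Phi_M^2M^{-4}(\kappa+\tau\kappa^2)\big).
\]
On the circle $|\dt|=r$ we have $\kappa\le C/(N^{-1}+|\sin\arg\dt|)$. The averages of $\kappa$ and $\kappa^2$ over it are thus $O(\log N)$ and $O(N)$. Also $r^{-2N-6}\le C(M/\pi)^{2N+6}$. Cauchy's formula and \eqref{Lam} yield
\[
A_{2N+6,M}=\Big(\frac M\pi\Big)^{2N+2}\Big[-\frac{216}{\pi^8}(N+2)|f_M|^2+O\big((\log N+\tau N)\Phi_M^2\big)\Big].
\]
For $M<M_0=\lceil N/\tau\rceil$, work in $\fA_{M_0}$. There $A$ is bounded on $|\dt|\le2/M_0$, so $|A_{2N+6,M}|\le C\Phi_M^2M_0^{2N+6}$. The terms with $M<M_0$ in the sum on the left of \eqref{key} obey the same bound. Summing over $M$ proves \eqref{key}.

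Finally take $N=2$ and $\tau=\tau_0$. Since $u$ is bounded in $\fA_M$ on $|\dt|\le2/M$, the coefficient of $z^mw^n$ in $u_j$ is at most $C\Phi_m\Phi_n(m+n+C)^j$. Summing over $m,n$ gives \eqref{gev}.
\end{proof}

\subsection{Growth of the coefficients and regularity of the boundary}\label{s3}

We prove (i). Gevrey classes are stable under composition, inversion and integration. So $\p\Omega$ is of class $\nu$ if and only if $b'$ is. For $0<\rho\le1$ set
\[
|X|_{N,\rho}=\max_{0\le j\le N}\frac{(j+1)^2\rho^j}{j!^\nu}\|X^{(j)}\|_{H^1}.
\]
Leibniz's rule gives $|XY|_{N,\rho}\le C|X|_{N,\rho}|Y|_{N,\rho}$, with an absolute constant. Also
\begin{equation}\label{prim}
\frac{(j+1)^2\rho^j}{j!^\nu}\|X^{(j)}\|_{H^1}\le\frac4j|X'|_{N,\rho}\qquad(1\le j\le N).
\end{equation}

Fix $C_1>\|b'\|_{H^1}$. Let $\rho_N$ be the largest $\rho\le1$ with $|b'|_{N,\rho}\le C_1$, and abbreviate $|\cdot|_N=|\cdot|_{N,\rho_N}$. The sequence $\rho_N$ is non-increasing. It has a positive limit exactly when $b'$ is of class $\nu$. By \eqref{prim} and the product rule, $|X|_N$ is bounded uniformly in $N$ for $X=b,\log\mu,\mu,g,g'$. The same then holds for
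\[
F=e^{i\theta}+\sum_{n\ge0}\big(|b_n|+|(b')_n|+|\mu_n|+|g_n|\big)e^{in\theta},
\]
and, if $C_2$ is large, for $\Phi=\sum_{j\ge0}(j+1)^{-2}(F/C_2)^j$. The Fourier coefficients of $\Phi$ form a majorant, because $\sum_{l\le j}(l+1)^{-2}(j-l+1)^{-2}\le C(j+1)^{-2}$. Moreover
\begin{equation}\label{top}
\sum_MM^{2N+2}\Phi_M^2\le C\Theta_N^2,\qquad\Theta_N:=\frac{N!^\nu}{(N+1)^2\rho_N^N}.
\end{equation}

If $b'$ is of class $\nu$, then \eqref{key} and \eqref{top} give $|A_{2N+6}|\le C^NN!^{2\nu}$. When $\nu=1$, the sequence $\Phi_n$ also decays exponentially, so \eqref{gev} holds for analytic boundaries.

Otherwise $\rho_N\to0$, and $\rho_N<\rho_{N-1}$ for infinitely many $N$. For such $N$ the maximum defining $|b'|_N$ equals $C_1$ and is attained at $j=N$. That is, $\|(b')^{(N)}\|_{H^1}=C_1\Theta_N$. By \eqref{prim}, $\|g^{(N)}\|_{H^1}\le C\Theta_N/N$. Hence
\[
\sum_{M\ge1}M^{2N+2}|f_M|^2\ge c\,\Theta_N^2
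\]
for large $N$ in this subsequence, with $c>0$. Fix $\tau$ small. Then \eqref{key} and \eqref{top} give, along the subsequence,
\[
\pi^{2N+2}|A_{2N+6}|\ge c'N\Theta_N^2-(CN)^{2N+6},\qquad c'>0 .
\]
So $(|A_{2N+6}|/N!^{2\nu})^{1/N}$ is unbounded. In view of \eqref{betaA}, this proves (i).

\subsection{Invariant curves with complex rotation number}\label{s4}

In \S\S\ref{s4}--\ref{s6} we assume that $\cB(\dt)=\dt^3A(\dt)$ converges near $0$. By (i) the boundary is analytic. So $L$ is holomorphic near the real diagonal, and \eqref{gev} holds.

Let $\cW_\sigma$ be the Banach algebra with norm $\|X\|_\sigma=\sum|X_n|e^{\sigma|n|}$. Write $t=|\im\dt|$ and $\nabla X=X^+-X^-$. The operator $\nabla$ has symbol $2i\sin n\dt$, and $\nabla^{-1}$ denotes its inverse on functions of zero mean.

There is $c_1>0$ such that, for $\sigma,|\dt|\le c_1$ and $\|u'\|_{\sigma+2t}\le c_1$, the map $u\mapsto E$ is analytic from $\cW_{\sigma+2t}$ to $\cW_\sigma$, with uniform bounds. Put
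\[
e=U'E,\qquad a=-L_{12}(U^-,U^+)\,U'^-\,U'^+ .
\]
We have $L_{12}=-\frac32h+O(h^3)$, and here $h=\dt(1+p)$ with $\|p\|_{\sigma+t}\le\|u'\|_{\sigma+2t}$. After decreasing $c_1$, we may therefore assume $\|2a/(3\dt)-1\|_{\sigma+t}\le\frac14$.

The linearization $\mathcal L$ of $E$ is a second-order difference operator, and $\mathcal LU'=E'$. Expanding it gives the identity of \cite{LM},
\begin{equation}\label{LM}
U'\mathcal L(U'v)=U'E'v-\nabla(a\nabla v).
\end{equation}
For a function $Y$, put $c_Y=-\av{Y/a}/\av{1/a}$.

\begin{Lem}\label{exact}
If $c_1$ is small, the following holds. Let $|\dt|\le c_1$ and $t=\im\dt>0$. Suppose that $\av u=0$, $\|u'\|_{2t}\le c_1$ and $\|E\|_0+\|E'\|_0\le\e\le t^{10}$. Then there is exactly one $U_*$ with
\[
E(U_*,\dt)=0,\qquad\av{U_*-U}=0,\qquad\|U_*-U\|_{2t}\le t^4 .
\]
It satisfies $\|U_*-U\|_{2t}\le C\e t^{-3}$ and, with $Y=\nabla^{-1}e$,
\begin{equation}\label{second}
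\cA(U_*,\dt)=\cA(U,\dt)-\tfrac12\av{(Y+c_Y)^2/a}+O(\e^3t^{-9}).
\end{equation}
If $U$ is holomorphic in $\dt$, then so are $U_*-\theta\in\cW_0$ and its action.
\end{Lem}

\begin{proof}
For $n\neq0$ we have $|\sin n\dt|\ge\sinh(|n|t)\ge cte^{|n|t}$. So $\nabla^{-1}$ maps $\cW_\sigma$ to $\cW_{\sigma+t}$ with norm $O(1/t)$. For $X$ of zero mean, the equations $\nabla(a\nabla v)=X$ and $\av{U'v}=0$ have a unique solution $v=\mathcal GX$. It is given by $a\nabla v=\nabla^{-1}X+c_{\nabla^{-1}X}$, and $\mathcal G:\cW_0\to\cW_{2t}$ has norm $O(t^{-3})$.

Write $V=U'v$ and $E(U+V)=E+\mathcal LV+\mathcal N(V)$, with $\mathcal N$ of second order. By \eqref{LM}, the function $U'E(U+V)$ is constant in $\theta$ if and only if
\[
v=\mathcal G(1-\cP)\big(e+U'E'v+U'\mathcal N(V)\big).
\]
The right side is a contraction of the ball $\|V\|_{2t}\le t^4$, with Lipschitz constant $O(t)$. Its fixed point satisfies $v=O(\e t^{-3})$ and $v-\mathcal Ge=O(\e^2t^{-9})$. By \eqref{mean} for $U+V$, the constant multiplied by $\av{1+V'/U'}$ is zero. Since $\|V'\|_0\le t^3$, the constant is zero.

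Next, $\mathcal LV=-E+O(\|V\|_{2t}^2)$. Taylor's formula therefore gives
\[
\cA(U_*,\dt)=\cA(U,\dt)+\tfrac12\av{e\,\mathcal Ge}+O(\e^3t^{-9}).
\]
Summation by parts turns this into \eqref{second}. Finally, the norms of the iterates are locally bounded in $\dt$. By Vitali's theorem, their Fourier coefficients and those of the limit are holomorphic.
\end{proof}

Let $U_N=\theta+\sum_{j\le N}u_j\dt^j$. By \eqref{gev}, for some $c>0$ and all large $N$, we have $\|U_N'-1\|_{\sigma_0}\le C|\dt|^2$ on the disc $|\dt|\le c/N$. On this disc $E(U_N,\dt)$ and $\cA(U_N,\dt)-\cB(\dt)$ are holomorphic and uniformly bounded, and they vanish at $0$ to order at least $N$. Schwarz's lemma gives, for a fixed $\sigma_1>0$,
\begin{equation}\label{schwarz}
\|E(U_N,\dt)\|_{\sigma_1}+|\cA(U_N,\dt)-\cB(\dt)|\le C(N|\dt|/c)^N .
\end{equation}

Fix a large $N_0>50$. For small $r_0$, Lemma \ref{exact} applies to $U_{N_0}$ on the connected set
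\[
\mathcal H=\{|\dt|<r_0,\ \im\dt>|\dt|^5\}.
\]
It gives a holomorphic family $U_*$ of exact solutions.

\begin{Lem}\label{sum}
$\cA(U_*,\dt)=\cB(\dt)$ for all $\dt\in\mathcal H$.
\end{Lem}

\begin{proof}
Given $\dt\in\mathcal H$, take $N=\lfloor c/(3|\dt|)\rfloor$. By \eqref{schwarz}, Lemma \ref{exact} applies to $U_N$ with $\e=C3^{-N}$. Since $\|U_N-U_{N_0}\|_{\sigma_0}=O(|\dt|^{N_0})$, uniqueness shows that it gives the same solution $U_*$. Hence
\[
|\cA(U_*,\dt)-\cB(\dt)|\le Ce^{-c'/|\dt|},\qquad c'>0 .
\]
In the variable $\zeta=-1/\dt$, the set $\mathcal H$ contains a half-plane $\im\zeta>C$. A holomorphic function on a half-plane which is $O(e^{-c'|\zeta|})$ vanishes identically, by the Phragm\'en--Lindel\"of principle.
\end{proof}

\subsection{Removing the resonances}\label{s5}

Fix a large number $\alpha$, and then a sufficiently small $\dt_*>0$. For $0<\eta\le\dt_*^2$ put
\[
D_\eta=\{|\dt-\dt_*|<\eta\},\qquad R_\eta=D_\eta\cap\{\im\dt>\eta^2\},\qquad\sigma=\eta^{1/3},\qquad\e=\eta^\alpha .
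\]
An \emph{$\eta$-approximation} is a family $U=\theta+u$, holomorphic in $\dt\in D_\eta$ and real for real $(\theta,\dt)$, with the following properties:
\begin{itemize}
\item $\av u=0$, $\|u'\|_{2\sigma}\le c_1$ and $\|E(U,\dt)\|_\sigma\le\e$;
\item on $R_\eta$, the exact solution given by Lemma \ref{exact} has action $\cB(\dt)$.
\end{itemize}

\begin{Lem}\label{step}
Let $U$ be an $\eta$-approximation with $\|u'\|_{2\sigma}\le c_1-\eta^9$. Put $\tilde\eta=\eta^{5/4}$ and $\tilde\sigma=\tilde\eta^{1/3}$. Then there is an $\tilde\eta$-approximation $\tilde U$ with $\|\tilde U'-U'\|_{2\tilde\sigma}\le\eta^9$ on $D_{\tilde\eta}$. The two exact solutions agree on $R_\eta\cap R_{\tilde\eta}$.
\end{Lem}

\begin{proof}
We write $X\lesssim Y$ for $|X|\le\eta^{-C}Y$, where $C$ is absolute and in particular independent of $\alpha$. Let $K=1/\tilde\sigma$. Since $\sigma K=\eta^{-1/12}$, the quantity $e^{-\sigma K/4}$ is smaller than any fixed power of $\eta$. So the Fourier modes $|n|>K$ of the functions below are negligible in $\cW_{20\tilde\sigma}$.

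Call $\pi j/n$, with $j\in\Z$ and $1\le n\le K$, a \emph{resonance}. Distinct resonances are at least $\pi\eta^{5/6}$ apart. If one of them is within $\eta/8$ of $\dt_*$, call it $\dt_0$ and put $R=\eta/4$. Otherwise put $\dt_0=\dt_*$ and $R=\eta/16$. Let $\Gamma$ be the circle $|\dt-\dt_0|=R$. It lies in $D_{\eta/2}$, it surrounds $D_{\eta/16}$, and it encloses no resonance other than possibly $\dt_0$. On $\Gamma$ we have $1/\sin n\dt\lesssim1$ for $0<|n|\le K$.

\emph{Step 1: the residue is small.} Let $Y$ be $\nabla^{-1}$ applied to the modes $0<|n|\le K$ of $e$. Inside $\Gamma$,
\[
Y=\frac{Y_{\rm res}}{\dt-\dt_0}+Z,
\]
where $Z$ is holomorphic in $\dt$, and $Y_{\rm res}$ is a real trigonometric polynomial of zero mean and degree at most $K$. Both are $\lesssim\e$. The function
\[
\Xi(\dt)=(\dt-\dt_0)^2\Big(\cB(\dt)-\cA(U,\dt)+\tfrac12\av{(Y+c_Y)^2/a}\Big)
\]
is holomorphic inside $\Gamma$, bounded by a constant on $\Gamma$, and real on the real axis.

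By \eqref{second} and the definition of an $\eta$-approximation, $\Xi\lesssim\e^3$ on the part of $\Gamma$ where $\im\dt\ge R/100$. By symmetry the same holds where $\im\dt\le-R/100$. These two arcs make up more than $99/100$ of $\Gamma$. Since $\log|\Xi|$ is subharmonic, $\Xi(\dt_0)\lesssim\e^{2.97}$.

At the real point $\dt_0$ we have $0<a\le1$, and the residue $c_{\rm res}$ of $c_Y$ is real. Thus
\[
2\,\Xi(\dt_0)=\av{(Y_{\rm res}+c_{\rm res})^2/a}\ge\av{Y_{\rm res}^2}.
\]
As $K\tilde\sigma=1$, it follows that $\|Y_{\rm res}\|_{20\tilde\sigma}\lesssim\e^{1.48}$.

From now on $X\approx Y$ means $X-Y\lesssim\e^{1.48}$. Each derivative or shift below costs at most $\tilde\sigma$ in the width of the strip, so all estimates hold in $\cW_{4\tilde\sigma}$. Derivatives in $\dt$ are estimated by Cauchy's formula on $D_{\eta/32}$. On $\Gamma$ we have
\begin{equation}\label{Z}
\nabla Z\approx e,
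\end{equation}
and by the maximum principle this also holds inside $\Gamma$.

\emph{Step 2: the second division.} We want $v$, holomorphic in $\dt$, with $\nabla(a\nabla v)\approx e$. Put
\[
\xi=U_\dt/U',\qquad W=a(2+\nabla\xi),\qquad W_0=\av W .
\]
Differentiating $E$ in $\dt$ gives $U'E_\dt=U'\mathcal LU_\dt-2\nabla a$. By \eqref{LM},
\begin{equation}\label{wr}
\nabla W=U_\dt E'-U'E_\dt=(\xi e)'-e_\dt .
\end{equation}
The right side is $\lesssim\e$. Divide the modes $0<|n|\le K$ by $2i\sin n\dt$ on $\Gamma$ and apply the maximum principle. This gives $W-W_0\lesssim\e$ inside $\Gamma$. Since $\av{W/a}=2$, we also have $|W_0|\ge|\dt|$.

Let $c_0=\frac12\av{\xi e}$ and
\[
v_1=\big(Z-\p^{-1}(Z_\dt+W-W_0)\big)^- .
\]
Differentiating \eqref{Z} in $\dt$ gives $e_\dt\approx\nabla Z_\dt+Z'^++Z'^-$. Together with \eqref{wr}, this yields $(\nabla v_1)'\approx2Z'-((\xi e)')^-$. Comparing means,
\[
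\nabla v_1\approx2Z+2c_0-(\xi e)^- .
\]
On the other hand,
\[
\nabla\big((Z^-+c_0)\xi\big)=(Z+c_0)\nabla\xi+(\xi\nabla Z)^-\approx(Z+c_0)\nabla\xi+(\xi e)^- .
\]
Define $v=W_0^{-1}\big(v_1+(Z^-+c_0)\xi\big)+\text{const}$, with the constant chosen so that $\av{U'v}=0$. Adding the last two relations gives
\[
a\nabla v\approx(Z+c_0)W/W_0\approx Z+c_0 .
\]
Hence $\nabla(a\nabla v)\approx e$. The function $v$ is holomorphic on $D_{\eta/32}$, real for real arguments, and $\lesssim\e$.

\emph{Step 3: the new approximation.} Let $\tilde U=U+U'v$. By \eqref{LM}, $\|E(\tilde U,\dt)\|_{\tilde\sigma}\lesssim\e^{1.48}$. For $\alpha$ large this is at most $\e^{1.25}=\tilde\eta^\alpha$, and $\|\tilde U'-U'\|_{2\tilde\sigma}\le\eta^9$.

The set $R_\eta\cap R_{\tilde\eta}$ is open and non-empty. On it, the exact solution near $\tilde U$ is within $2\eta^9<t^4$ of $U$. By Lemma \ref{exact} it equals the exact solution near $U$, so its action is $\cB$. By the identity theorem, its action is $\cB$ on all of $R_{\tilde\eta}$.
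\end{proof}

\subsection{Existence of the foliation and end of the proof of Theorem \ref{main}}\label{s6}

Take $N_0>2\alpha$ and $\eta_0=\dt_*^2$. Then $R_{\eta_0}\subset\mathcal H$. By \eqref{schwarz} and Lemma \ref{sum}, $U^{(0)}=U_{N_0}$ is an $\eta_0$-approximation for every sufficiently small $\dt_*>0$. Iterating Lemma \ref{step} gives $\eta_j$-approximations $U^{(j)}$, with $\eta_{j+1}=\eta_j^{5/4}$. At $\dt=\dt_*$ they converge in $C^1$ to a real function $U_\infty(\cdot,\dt_*)$ with
\[
E(U_\infty,\dt_*)=0,\qquad U_\infty'=1+O(\dt_*^2).
\]
The chords from $U_\infty(\theta,\dt_*)$ to $U_\infty(\theta+2\dt_*,\dt_*)$ therefore form an invariant graph with rotation number $\dt_*/\pi$.

We check that these graphs depend continuously on $\dt_*$. The exact solutions on the sets $R_{\eta_j}$ continue $U_*$ analytically along the vertical segment above $\dt_*$. By Cauchy's estimate and $\sum\eta_j^9/\eta_{j+1}<1$, the derivatives $\p_\dt U^{(j)}$ are uniformly bounded on $D_{\eta_j/2}$. Given a small $t>0$, choose $j$ with $\eta_{j+1}\le2t\le\eta_j$. Comparing with $U^{(j)}$, we get
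\[
\|U_*(\cdot,\dt_*+it)-U_\infty(\cdot,\dt_*)\|_0\le Ct,
\]
locally uniformly in $\dt_*$. For fixed $t$, the function $U_*(\cdot,\dt_*+it)$ is continuous in $\dt_*$, because analytic continuations along nearby paths agree. So $U_\infty$ is continuous in $\dt_*$.

Invariant graphs with different rotation numbers are disjoint, and our graphs tend to $\{\vartheta=0\}$ as $\dt_*\to0$. Above each boundary point, the angle is thus a continuous injective function of $\dt_*$ that tends to $0$. Hence the graphs form a continuous foliation of a neighbourhood of $\{\vartheta=0\}$. This proves (ii).

The theorem quoted in \S1.2 now shows that $\Omega$ is an ellipse. Conversely, the series converges for every ellipse (see \S\ref{ell}). This proves (iii). \qed

\subsection{Proof of Theorem \ref{spec} and of the corollaries}\label{s7}

Let $\mathsf w(t)=\operatorname{Tr}\cos(t\sqrt{-\Delta})$ be the Dirichlet or Neumann wave trace. An orbit has \emph{type $(1,q)$} if it has $q$ reflections and winds once, in either direction. We use four known facts.

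\begin{itemize}
\item[(a)] For $q\ge q_0$, the lengths of orbits of type $(1,q)$ are the critical values of a smooth function $L_q$ on $\p\Omega$. Its range $\Delta_q=[t_q,T_q]$ has length $O(q^{-\infty})$, and $T_q=-q\beta(1/q)$ \cite[\S\S5--6]{MM}.
\item[(b)] The positive singularities of $\mathsf w$ lie in the closure of the union of the length spectrum and $\ell_0\mathbb N$ \cite{AM}.
\item[(c)] For $q\ge q_0$, the orbits of type $(1,q)$ contribute to $\mathsf w$ the term
\[
\operatorname{Re}\Big(\e_q\int_0^\infty\!\!\int_{\p\Omega}e^{i\xi(t-L_q(s))}\xi^{1/2}a_q(t,s,\xi)\,ds\,d\xi\Big).
\]
Here $|\e_q|=1$, and $a_q$ is a classical symbol of order $0$ with principal part $a_q^0(s)>0$. On an interval containing no other lengths and no multiple of $\ell_0$, this term equals $\mathsf w$ up to a smooth function. See \cite[\S6 and Proposition 6.11]{MM}, and \cite[\S5]{HZ} for the correct power of $\xi$.
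\item[(d)] The values of a $C^\infty$ function at its critical points in a compact set have \emph{box dimension zero}: for every $\gamma>0$ they can be covered by $O(\e^{-\gamma})$ intervals of length $\e$ \cite{Yomdin}.
\end{itemize}

The term in (c) is singular. This is known \cite{MM,HZ}, and here is a short proof. Let $\mathsf m$ be the image of $a_q^0\,ds$ under $L_q$. If the term were smooth, a localized Fourier transform would give $\hat{\mathsf m}(\xi)=O(1/|\xi|)$. Then $\mathsf m$ would have an $L^2$ density, so $\mathsf m([T_q-\e,T_q])=o(\sqrt\e)$. But this measure is at least $c\sqrt\e$, because $L_q$ is smooth at its maximum.

Consider now a periodic orbit of length at most $3\ell_0/2$, with $n$ reflections. It has a chord of length $O(1/n)$. In Lazutkin's coordinates \cite{Laz} the billiard map is $(x,y)\mapsto(x+y+O(y^3),y+O(y^4))$. So, after reversing the orbit if necessary, all its angles are $O(1/n)$. Each chord is then $1-O(n^{-2})$ times its arc. For large $n$ the orbit therefore has type $(1,n)$, and its length is $\ell_0-O(n^{-2})$. The same formula shows that periodic orbits with boundedly many reflections have chords bounded below. By (d), the lengths of such orbits have box dimension zero.

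Let $\mathcal Z$ be the closure of the set of lengths, at most $3\ell_0/2$, of periodic orbits that are not of type $(1,q)$ with $q\ge q_0$. Let $\Sigma$ be either the closure of the length spectrum or the singular support of $\mathsf w$. For $q_0$ large the intervals $\Delta_q$ are disjoint, and we have shown:
\begin{itemize}
\item $\mathcal Z$ has box dimension zero, and so has $\Sigma\cap(0,\ell)$ for every $\ell<\ell_0$;
\item $\Sigma\cap(0,\ell_0)\subset\mathcal Z\cup\bigcup_{q\ge q_0}\Delta_q$;
\item $\Sigma$ meets every $\Delta_q$ that is disjoint from $\mathcal Z$.
\end{itemize}

Put $\gamma=\beta_3/6>0$. For $t\in\Delta_q$, the expansion \eqref{series} gives
\begin{equation}\label{cluster}
(\ell_0-t)^{-1/2}=q/\sqrt\gamma+O(1/q).
\end{equation}
The intervals $\Delta_q$ with $Q\le q\le2Q$ are therefore at least $cQ^{-3}$ apart. So a set of box dimension zero meets only $O(Q^{1/2})$ of them. It follows that $\Sigma\cap(0,\ell_0)$ does not have box dimension zero. Hence $\Sigma$ determines $\ell_0$.

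Now let $\Omega$ and $\tilde\Omega$ have the same $\Sigma$, and hence the same perimeter. Call $q$ \emph{good} if $\Delta_q$ is disjoint from $\mathcal Z\cup\tilde{\mathcal Z}$. The good integers have density one. For each of them, $\Delta_q$ contains a point of $\Sigma$, and this point lies in some $\tilde\Delta_{\tilde q}$. By \eqref{cluster},
\[
\tilde q=q\sqrt{\tilde\gamma/\gamma}+o(1).
\]
There are arbitrarily large pairs of consecutive good integers, so $\sqrt{\tilde\gamma/\gamma}$ is an integer. By symmetry its inverse is an integer too. Thus $\gamma=\tilde\gamma$, and $\tilde q=q$ for all large good $q$. Along these $q$ we have $T_q-\tilde T_q=O(q^{-\infty})$. So all the coefficients agree, which proves Theorem \ref{spec}.

If $\Omega$ has the coefficients of an ellipse $\mathcal E$, then its series converges. By Theorem \ref{main}, $\Omega$ is an ellipse, and by \cite[Proposition 1]{S} it is isometric to $\mathcal E$. This is Corollary \ref{cor1}. Together with Theorem \ref{spec} it gives Corollary \ref{cor2}. \qed

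\section{Some examples}\label{examples}

\subsection{The first coefficients and the disc}

The recursion gives $A=1+\av g\dt^2+O(\dt^4)$. Put
\[
\mathcal I_3=\int k^{2/3}ds=2\pi\lambda,\qquad\mathcal I_5=\int\big(9k^{4/3}+8k^{-8/3}(dk/ds)^2\big)ds .
\]
Then $\av g=-\lambda\mathcal I_5/(360\pi)$, and \eqref{betaA} gives
\[
\beta_3=\mathcal I_3^3/4,\qquad\beta_5=-\mathcal I_3^4\mathcal I_5/144,
\]
in agreement with \cite[Theorem 1]{S}. For a disc of radius $R$ we have $\lambda^3=R$, $\mu=1$ and $u=0$. So $\dt^3A=6(\dt-\sin\dt)$ and $\beta(\omega)=-2R\sin\pi\omega$.

\subsection{Billiard in an ellipse}\label{ell}

Let $\mathsf h(\psi)$ be the support function of an ellipse $\mathcal E$ centred at the origin, where $\psi$ is the normal angle. Its radius of curvature is proportional to $\mathsf h^{-3}$. The quantity $J=\sin\vartheta/\mathsf h(\psi)$ is Joachimsthal's first integral. For small $J$, the invariant area $\sin\vartheta\,ds\,d\vartheta$ induces on the level curve the invariant probability measure
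\[
dm_J=\frac{d\psi}{n(J)\,\mathsf h\sqrt{1-J^2\mathsf h^2}},\qquad n(J)=\int_0^{2\pi}\frac{d\psi}{\mathsf h\sqrt{1-J^2\mathsf h^2}} .
\]
The direction of motion turns by $2\vartheta$ at each reflection. Also, $-\beta'$ is the integral of $\cos\vartheta\,ds$ over the invariant curve \cite{Siburg}. Hence
\[
\pi\omega=\int\arcsin(J\mathsf h)\,dm_J,\qquad\beta'(\omega)=-\oint\sqrt{1-J^2\mathsf h^2}\,ds .
\]
Both expressions are analytic in $J$ near $0$, and $d\omega/dJ>0$ at $0$. So $\beta$ extends analytically to a neighbourhood of $0$, as is well known \cite{S,Bialy}.

\begin{proof}[Proof of Proposition \ref{finite}]
We use a first variation formula that goes back to Guillemin and Melrose \cite{GM}. Replace $\mathsf h$ by $\mathsf h+\mathsf g$, where $\mathsf g$ is a small real trigonometric polynomial of degree at most $2n+6$. By \S\ref{s1}, each $\beta_j$ is a smooth function of $\mathsf g$.

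The series \eqref{series} is a formal critical value. Its differential at $\mathsf g=0$ is therefore obtained by varying the chord lengths along the formal solution for $\mathcal E$. By uniqueness, this solution is the Taylor series of the parametrization of the invariant curves by the measures $m_J$. Each reflection contributes $2\mathsf g\sin\vartheta$ to the length. So the differential is the Taylor series in $\omega$ of
\[
-2\int\mathsf g\sin\vartheta\,dm_J=-\frac{2J}{n(J)}\int_0^{2\pi}\frac{\mathsf g\,d\psi}{\sqrt{1-J^2\mathsf h^2}} .
\]
Thus $d\beta_{2j+1}(\mathsf g)$ is a linear combination of the integrals $\int\mathsf g\,\mathsf h^{2l}d\psi$ with $l\le j$, and the coefficient of the last one is non-zero.

Since $\mathcal E$ is not a disc, $\mathsf h^2$ is a trigonometric polynomial of degree exactly $2$. The functionals $d\beta_1,d\beta_3,\dots,d\beta_{2n+1}$ are therefore linearly independent on our space of perturbations. By the implicit function theorem, their common level set near $\mathsf g=0$ is a manifold of dimension $(4n+13)-(n+1)>5$. Ellipses depend on five parameters, so this manifold contains other domains arbitrarily close to $\mathcal E$.
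\end{proof}

\end{document}
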